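\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\SLE}{\mathrm{SLE}_2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}[theorem]{Result}

\begin{document}

\title{The shape of a random subtree of the grid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Choose a subtree of a graph with probability proportional to $x^k$, where $k$ is its order. The mean of $k$ is the mean subtree order with weight $x$, and this article is about the shape of the subtree itself. We prove that for every sufficiently large fixed $x$, the random subtree of a planar grid has a conformally invariant scaling limit. The limit is that of the uniform spanning tree, whose branches are $\SLE$ curves. Our main tool, the \emph{Conductance Lemma}, represents every weak local perturbation of the uniform spanning tree exactly as a weighted spanning tree whose edges have random conductances $\frac12$ and $\frac32$. It leads to a general universality theorem: no such perturbation that respects the symmetries of the lattice changes the scaling limit.
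\end{abstract}

\section{Introduction}

Jamison~\cite{j1} introduced the mean subtree order as a first measure of what a typical subtree looks like. Most work since then has been extremal. Mol and Oellermann~\cite{mo} and Cambie, Wagner and Wang~\cite{cww} described the trees of largest mean, and a computer-assisted proof of Jamison's conjecture that these trees are caterpillars is reported in~\cite{jiang}. The extremal problems for connected graphs are treated in~\cite{cjw,cjlm}. The whole distribution of the order has been studied for trees~\cite{rw} and for dense graphs~\cite{chin,ww}.

Much less is known about the geometry of a random subtree, and the natural test case is the square grid. Schramm~\cite[Problem 2.8]{icm} asked for the scaling limit of a random subtree of given order in $\Z^2$, suspecting that conformal invariance might hold; see~\cite{fm} for simulations. At the opposite end of the range of densities, Lawler, Schramm and Werner~\cite{lsw} proved conformal invariance for the uniform \emph{spanning} tree. Their proof rests on an exact connection with simple random walk, which is lost as soon as the tree may leave vertices out. Dense polymers are nevertheless expected to have a universal limit~\cite{ds}; the corresponding conjecture for supercritical self-avoiding walk is discussed in~\cite{dky}.

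We prove such a statement for subtrees. Give a subtree of order $k$ the weight $x^k$, as in the subtree polynomial, and keep $x$ fixed as the grid grows. If $x$ exceeds an absolute constant, then the random subtree has the same scaling limit as the uniform spanning tree (Theorems~\ref{wired} and~\ref{free}). For an integer $x$, this is a statement about the \emph{uniformly} random subtree of the grid with every edge repeated $x$ times. Our constant is very large, and we do not reach the value $x=1$. On the other hand, the proof applies to every weak, symmetric, local reweighting of the uniform spanning tree (Theorem~\ref{universal}). We know of no earlier proof of convergence to $\SLE$ for an interacting model of this kind.

The closest idea known to us is due to Biskup and Spohn~\cite{bs}, who found the scaling limit of certain gradient fields by writing them as Gaussian fields in a random environment. Spanning trees in a random environment also arise for the arboreal gas~\cite{bchs}. In both cases the representation comes from the special form of the model, whereas ours is available for any weak perturbation. Weakly interacting dimers have been analysed by renormalization~\cite{gmt}, at the level of the height function. The convergence of loop-erased walk on general planar graphs, which we use as a black box, is due to Yadin and Yehudayoff~\cite{yy}.

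The article is organized as follows. Section~\ref{background} fixes notation and lists the known results that we need. In Section~\ref{conductance} we complete a random subtree to a spanning tree and prove the Conductance Lemma. In Section~\ref{signs} we show that the resulting conductances are statistically the same in all parts of the grid and in both directions. Section~\ref{walk} deduces that the random walk in these conductances looks like Brownian motion. The limit of the tree is found in Section~\ref{limit}, and we return to subtrees in Section~\ref{subtrees}.

\section{Background and Preliminaries}\label{background}

Graphs may have multiple edges. We write $\tau(G)$ for the number of spanning trees of $G$, and $G/A$ for the graph obtained by identifying the vertices of $A$. The \emph{subtree polynomial} of $G$ is $\Phi_G(x)=\sum_T x^{|V(T)|}$, summed over all nonempty subtrees. The \emph{random subtree with weight $x$} takes the value $T$ with probability $x^{|V(T)|}/\Phi_G(x)$, so its mean order is $x\Phi_G'(x)/\Phi_G(x)$. If $G$ has a root, we use only the subtrees containing the root, which corresponds to Jamison's local mean. The letter $C$ denotes constants that may change from line to line.

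For a finite set $\Lambda\subset\Z^2$, let $E_\Lambda$ be the set of lattice edges with at least one end in $\Lambda$. The \emph{wired grid} $G_\Lambda$ has edge set $E_\Lambda$, and all vertices outside $\Lambda$ are identified to form its root. Throughout, $D$ is a bounded Jordan domain whose boundary has zero area. We fix sets $\Lambda_n\subseteq\Z^2\cap nD$ such that $\Z^2\setminus\Lambda_n$ is connected, and such that for every compact $A\subset D$ we have $\Z^2\cap nA\subseteq\Lambda_n$ for large $n$.

Let $T$ be a subtree of $G_{\Lambda_n}$ containing the root. The \emph{branch} of a vertex is its path to the root in $T$, read as a lattice path ending at its first vertex outside $\Lambda_n$, and scaled by $1/n$. The distance between two curves is the infimum of their uniform distance over all increasing parametrizations. Let $\B(T)$ be the set of all branches of $T$, together with the constant curves at the points of $\partial D$. We compare compact sets of curves in the Hausdorff metric, in the manner of~\cite{abnw}. These metric spaces are complete and separable, and we compare laws on them in the Prokhorov metric.

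Let $\Omega$ be the set of all assignments of signs $s_e\in\{-1,1\}$ to the edges of $\Z^2$. Each $s\in\Omega$ defines a network with conductances
\[
c_e=1+\tfrac12 s_e .
\]
The \emph{walk} in this network chooses an edge with probability proportional to its conductance, and \emph{harmonic} refers to this walk. The \emph{energy} of a function $u$ is $\sum_e c_e(\nabla_e u)^2$. The \emph{$s$-weighted tree} of $G_\Lambda$ is the spanning tree $F$ chosen with probability $\prod_{e\in F}c_e/\tau_s(G_\Lambda)$, where $\tau_s(G_\Lambda)$ is the normalizing sum. The following facts are due to Kirchhoff, Rayleigh and Wilson; see~\cite[Chapters 2 and 4]{lp}.

\begin{result}\label{wilson}
Let $F$ be the $s$-weighted tree of $G_\Lambda$.
\begin{enumerate}
\item The probability that $e\in F$ does not increase if the conductance of another edge is increased, or if vertices are identified.
\item Given the branches of any set of vertices, the branch of a further vertex, up to its first visit to those branches or to the root, is the loop erasure of the walk from that vertex stopped at that set.
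\end{enumerate}
\end{result}

We also need the Harnack inequality~\cite{delmotte}. Here $B(v,r)$ is the Euclidean disc with centre $v$ and radius $r$.

\begin{result}\label{harnack}
There is a constant $C$ such that for all $s\in\Omega$, every nonnegative function $u$ that is harmonic on $B(v,2r)$ satisfies $\max_{B(v,r)}u\le C\min_{B(v,r)}u$.
\end{result}

\noindent
Testing the equation against $\zeta^2u$ for a cutoff function $\zeta$ gives the standard \emph{Caccioppoli inequality}: if $u$ is harmonic on $B(v,2r)$, then its energy on $B(v,r)$ is at most $C\max u^2$.

Let $U$ be a bounded simply connected domain with locally connected boundary, and let $z\in U$. A conformal map $\varphi$ from the unit disc onto $U$ with $\varphi(0)=z$ extends continuously to the closed disc. The \emph{$\SLE$ curve from $z$ in $U$} is the image under $\varphi$ of the time reversal of radial $\SLE$ started at a uniform point of the circle. Almost surely it is simple, meets $\partial U$ only at its end, and avoids any given point other than $z$~\cite{rs}. The next result is a special case of~\cite[Theorem 1.1]{yy}. (Erasing loops forwards or backwards gives the same law.)

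\begin{result}\label{YY}
Fix $s\in\Omega$. Suppose that the walk from $0$, scaled by $1/m$ and stopped on leaving the unit disc, converges in law to stopped Brownian motion as $m\to\infty$. Then for every Jordan domain $U\ni0$ with analytic boundary, the loop erasure of the scaled walk stopped on leaving $U$ converges in law to the $\SLE$ curve from $0$ in $U$.
\end{result}

Call two lattice edges \emph{close} if their midpoints are at distance at most $1$. A \emph{polymer} is a finite nonempty set of edges that is connected under this relation. Each edge is close to eight others, so it lies in at most $64^k$ polymers of size $k$. Given real numbers $w_X$ indexed by polymers and a finite edge set $Y$, put
\[
Z_Y=\sum_{\{X_1,\dots,X_j\}}w_{X_1}\cdots w_{X_j},
\]
where the sum is over all families of pairwise disjoint polymers in $Y$, including the empty family. The theorem of Koteck\'y and Preiss~\cite{kp}, applied with $a(X)=|X|$ and $d(X)=|X|\log1000$, gives the following.

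\begin{result}\label{KP}
There is $\delta_0\in(0,1)$ such that if $|w_X|\le\delta_0^{|X|}$ for all polymers $X$, then every $Z_Y$ is positive, and
\[
\log Z_Y=\sum_{X\subseteq Y}V_X,\qquad |V_X|\le1000^{-|X|}.
\]
The sum is over polymers, and $V_X=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}\log Z_Y$ depends only on the weights of polymers contained in $X$.
\end{result}

\noindent
We will use the resulting bound
\begin{equation}\label{sumV}
\sum_{X\ni e}|X|\,1000^{-|X|}\le\sum_{k\ge1}k\,(0.064)^k<0.1 .
\end{equation}

\section{The Conductance Lemma}\label{conductance}

We begin by defining the class of random trees to which our method applies. Put $\delta=\delta_0/5$.

\begin{definition}\label{weak}
A \emph{weak perturbation} consists of functions $w^n_X\colon\{0,1\}^X\to\R$, one for each $n$ and each polymer $X\subseteq E_{\Lambda_n}$, with the following properties.
\begin{enumerate}
\item $|w^n_X|\le\delta^{|X|}$.
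\item There is a family of \emph{bulk weights} $w_X$, with $|w_X|\le\delta^{|X|}$, that is invariant under lattice translations and under the quarter turn about $0$. We have $w^n_X=w_X$ whenever all ends of edges of $X$ are at distance more than $3$ from $\Z^2\setminus\Lambda_n$.
\end{enumerate}
For $\eta\in\{0,1\}^{E_{\Lambda_n}}$, let $\Psi_n(\eta)$ be the value of $Z_{E_{\Lambda_n}}$ for the weights $w^n_X(\eta|_X)$. The \emph{perturbed tree} $F_n$ is the spanning tree $F$ of $G_{\Lambda_n}$ chosen with probability proportional to $\Psi_n(1_F)$.
\end{definition}

If all weights are zero, then $F_n$ is the uniform spanning tree. To see that subtrees give another example, let $T$ be the random subtree with weight $x$ of a connected graph $G$ on a vertex set $V$, with or without a root. The \emph{holes} of $T$ are the components of $G-V(T)$. The \emph{completion} of $T$ is a spanning tree chosen uniformly among those containing $T$. For a connected set $A\subsetneq V$ that avoids the root, let $E(A)$ be the set of edges with an end in $A$, and for an edge set $F$ put
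\[
w_A(F)=\frac{x^{-|A|}}{\tau(G/(V\setminus A))}\quad\text{if } |F\cap E(A)|=|A|,\qquad w_A(F)=0\quad\text{otherwise}.
\]

\begin{lemma}\label{completion}
The probability that the completion equals $F$ is proportional to $\sum\prod_i w_{A_i}(F)$, where the sum is over all families $\{A_i\}$ for which the sets $E(A_i)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
The families in the sum are exactly the families of components of the sets $W\subsetneq V$ that avoid the root. A subtree with holes $A_i$ has weight proportional to $\prod_i x^{-|A_i|}$, and it has $\prod_i\tau(G/(V\setminus A_i))$ completions. A spanning tree $F$ contains a subtree with vertex set $V\setminus W$ if and only if the forest $F-W$ is connected, that is, if and only if $|F\cap E(W)|=|W|$. The subtree is then unique. Since $|F\cap E(A_i)|\ge|A_i|$ always holds, the condition says that equality holds for every $i$.
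\end{proof}

We apply this to two graphs. One is $G_{\Lambda_n}$. The other is the ordinary $n\times n$ grid $\Gamma_n$, which has no root and which we draw on the points $\{\frac12,\frac32,\dots,n-\frac12\}^2$. For $\Gamma_n$ we always take $D=(0,1)^2$ and $\Lambda_n=\{1,\dots,n-1\}^2$. Then $G_{\Lambda_n}$ is the planar dual of $\Gamma_n$, and the edges of $E_{\Lambda_n}$ not crossing a spanning tree $F$ of $\Gamma_n$ form a spanning tree $F^*$ of $G_{\Lambda_n}$. Put $x_0=(4/\delta)^4$.

\begin{corollary}\label{isweak}
Let $x\ge x_0$. The completion of the random subtree of $G_{\Lambda_n}$ is a perturbed tree. So is the dual of the completion of the random subtree of $\Gamma_n$.
\end{corollary}

\begin{proof}
An edge and its dual have the same midpoint, so in both cases we may regard $E(A)$ as a polymer. Let $w^n_X$ be the sum of $w_A$ over all $A$ with $E(A)=X$, written in the dual variables in the second case. There are at most $4^{|X|}$ such sets $A$, and each has $|A|\ge|X|/4$. Hence $|w^n_X|\le(4x^{-1/4})^{|X|}\le\delta^{|X|}$. Away from the boundary, the definition of $w_A$ refers only to the infinite lattice, which gives the second property.
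\end{proof}

We come to the key lemma. It trades the interaction between the edges of the tree for an interaction between signs.

\begin{lemma}[Conductance Lemma]
For every weak perturbation and every $n$, there is a random $s\in\{-1,1\}^{E_{\Lambda_n}}$, coupled with $F_n$, such that given $s$, the tree $F_n$ is the $s$-weighted tree. The law of $s$ is
\begin{equation}\label{nu}
\nu_n(s)\ \propto\ \tau_s(G_{\Lambda_n})\exp\Big(\sum_{X\subseteq E_{\Lambda_n}}V^n_X(s)\Big),
\end{equation}
where $V^n_X$ depends only on the signs in the polymer $X$, and $|V^n_X|\le1000^{-|X|}$. Away from the boundary, in the sense of Definition~\ref{weak}, the functions $V^n_X$ agree with a family $V_X$ that obeys the same bound and is invariant under translations and the quarter turn.
\end{lemma}

\begin{proof}
Extend $w^n_X$ and $\Psi_n$ to real arguments as polynomials of degree at most one in each variable. The polymers in a family are disjoint, so the formula defining $\Psi_n$ remains valid for these extensions. Since $|t|+|1-t|\le5$ for $t=\pm2$, interpolation gives $|w^n_X(2s)|\le(5\delta)^{|X|}=\delta_0^{|X|}$. By Result~\ref{KP},
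\[
\Psi_n(2s)=\exp\Big(\sum_XV^n_X(s)\Big)>0
\]
with functions $V^n_X$ as described. We may therefore give each pair $(s,F)$ a probability proportional to
\[
\Psi_n(2s)\prod_{e\in F}\big(1+\tfrac12s_e\big).
\]
The law of $s$ is then~\eqref{nu}, and given $s$, the tree is $s$-weighted.

It remains to find the law of $F$. Put $\eta=1_F$. For a fair sign $s_e$ we have
\[
\E\big[1+\tfrac12s_e\eta_e\big]=1\qquad\text{and}\qquad\E\big[2s_e\big(1+\tfrac12s_e\eta_e\big)\big]=\eta_e .
\]
Applying this to each monomial of $\Psi_n$, we see that the average of $\Psi_n(2s)\prod_e(1+\frac12s_e\eta_e)$ over independent fair signs is $\Psi_n(\eta)$. Thus $F$ has the law of $F_n$.
\end{proof}

\section{The distribution of the signs}\label{signs}

The factor $\tau_s$ in~\eqref{nu} makes distant signs interact, and this interaction is not assumed to be small. We control it with the observation that every spanning tree has the same number of edges. The comparison below is a form of path coupling~\cite{bd}. We write $s^f$ for $s$ with the sign at $f$ reversed, and $d(s,s')$ for the Hamming distance.

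\begin{lemma}\label{couple}
Let $\nu'$ be a positive probability measure on $\{-1,1\}^{E_{\Lambda_n}}$. Let $p_e(s)$ and $p'_e(s)$ be the conditional probabilities that $s_e=1$ given the other signs, under $\nu_n$ and $\nu'$ respectively. If $\sum_e|p_e(s)-p_e'(s)|\le M$ for all $s$, then there is a coupling of $\nu_n$ and $\nu'$ with $\E\,d(s,s')\le2M$.
\end{lemma}

\begin{proof}
Let $m_e$ be the probability that $e$ lies in the $s$-weighted tree, and let $q_e$ be the same probability after $c_e$ is reset to $1$. Then $q_e=m_e/(m_e+c_e(1-m_e))$, and
\begin{equation}\label{odds}
\log\frac{p_e}{1-p_e}=\log\frac{1+q_e/2}{1-q_e/2}+\sum_{X\ni e}\big(V^n_X|_{s_e=1}-V^n_X|_{s_e=-1}\big).
\end{equation}
For fixed $c_e$, the first term on the right is a function of $m_e$ with Lipschitz constant at most $\frac43\cdot2$. Also, $p_e$ is a function of the left side with Lipschitz constant $\frac14$.

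Now reverse the sign at $f$. By Result~\ref{wilson}, all the $m_e$ with $e\ne f$ move in the same direction. Since $\sum_em_e=|\Lambda_n|$, their total change equals the change in $m_f$. The odds $m_f/(1-m_f)$ change by a factor of $3$, so this change is at most $\frac14\log3<0.3$. Together with~\eqref{sumV}, this gives
\begin{equation}\label{contract}
\sum_e|p_e(s)-p_e(s^f)|\le\tfrac23\cdot0.3+0.1<\tfrac12 .
\end{equation}

Consider the Markov chain on pairs $(s,s')$ that picks an edge uniformly and resamples both of its signs from their conditional laws, using one uniform random variable for both. Any stationary law of this chain has marginals $\nu_n$ and $\nu'$, and under it the probability that $s_e\ne s'_e$ is $\E|p_e(s)-p_e'(s')|$. Sum over $e$, and use~\eqref{contract} to change $s$ into $s'$ one sign at a time. We obtain $\E\,d(s,s')\le\frac12\E\,d(s,s')+M$.
\end{proof}

For an integer $L\ge2$, an \emph{$L$-box} is a set $Lz+\{1,\dots,L-1\}^2$ with $z\in\Z^2$. Distinct $L$-boxes $A$ have disjoint edge sets $E_A$. Let $\nu^L$ be the law on $\Omega$ under which the boxes are independent, the signs on $E_A$ have law proportional to $\tau_s(G_A)\exp\sum_{X\subseteq E_A}V_X(s)$, and all other signs are independent and fair.

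\begin{lemma}\label{boxes}
For fixed $L$, the signs on $E_{\Lambda_n}$ under $\nu_n$ and $\nu^L$ can be coupled so that $\E\,d(s,s')\le Cn^2/L+o(n^2)$, where $C$ depends only on $D$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_n$. Let $\Lambda'$ be the union of those $L$-boxes for which every vertex within distance $4$ of the box lies in $\Lambda$. Then $|\Lambda\setminus\Lambda'|\le Cn^2/L+o(n^2)$. Let $\nu'$ agree with $\nu^L$ on $E_{\Lambda'}$ and have independent fair signs on $E_\Lambda\setminus E_{\Lambda'}$. There are at most $4|\Lambda\setminus\Lambda'|$ of these other edges, so it suffices to verify the hypothesis of Lemma~\ref{couple} with $M=C|\Lambda\setminus\Lambda'|$, summing only over $e\in E_{\Lambda'}$.

For such $e$, compare~\eqref{odds} with the corresponding formula for $\nu'$. Let $m'_e$ be the probability that $e$ lies in the $s$-weighted tree of $G_{\Lambda'}$. This tree consists of independent trees in the boxes. The graph $G_{\Lambda'}$ arises from $G_\Lambda$ by identifying vertices, so $m'_e\le m_e$, and hence
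\[
\sum_{e\in E_{\Lambda'}}|m_e-m'_e|\le|\Lambda|-|\Lambda'| .
\]
The two sums over polymers differ only in those $X$ that meet the edge set of a box without being contained in it. Each such $X$ has an edge within bounded distance of $\Lambda\setminus\Lambda'$. By~\eqref{sumV}, their total contribution is at most $C|\Lambda\setminus\Lambda'|$.
\end{proof}

Let $\theta_z$ denote the shift of $\Omega$ by $z$, and call a function on $\Omega$ \emph{local} if it depends on finitely many signs. All rectangles have sides parallel to the axes.

\begin{lemma}\label{ergodic}
There is an ergodic translation-invariant law $\mu$ on $\Omega$, invariant under the quarter turn, with the following property. If $g$ is local, $Q$ is a closed rectangle in $D$, and $s$ has law $\nu_n$, then
\[
n^{-2}\sum_{z\in nQ}g(\theta_zs)\longrightarrow\mu(g)\,|Q|\quad\text{in probability}.
\]
\end{lemma}

\begin{proof}
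Let $\mu_L$ be the law obtained by shifting $\nu^L$ by a uniform element of $\{0,\dots,L-1\}^2$. It is invariant under translations and the quarter turn. Put $\ell(g)=\sum_e\max_s|g(s)-g(s^e)|$. By Lemma~\ref{boxes} and the law of large numbers for independent boxes,
\[
\limsup_{n\to\infty}\E\Big|n^{-2}\sum_{z\in nQ}g(\theta_zs)-\mu_L(g)|Q|\Big|\le C\ell(g)/L .
\]
Using this for two values of $L$ and one fixed $Q$, we see that $\mu_L$ converges weakly to a law $\mu$ with $|\mu(g)-\mu_L(g)|\le C\ell(g)/L$. The stated convergence and the symmetries follow.

For ergodicity, let $g_R=|R^{-2}\sum_{z\in[0,R)^2}g\circ\theta_z-\mu(g)|$. Then $\ell(g_R)\le\ell(g)$, so
\[
\limsup_{R\to\infty}\mu(g_R)\le\limsup_{R\to\infty}\mu_L(g_R)+C\ell(g)/L\le2C\ell(g)/L .
\]
Since $L$ is arbitrary, the averages of every local function converge to a constant in $L^1(\mu)$.
\end{proof}

\begin{definition}
Let $s_k\in\Omega$ and $m_k\to\infty$. The sequence $(s_k,m_k)$ is \emph{typical} if, for every local $g$ and every rectangle $Q$ in the plane,
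\[
m_k^{-2}\sum_{z\in m_kQ}g(\theta_zs_k)\longrightarrow\mu(g)\,|Q| .
\]
\end{definition}

It is enough to check countably many pairs $(g,Q)$. By the ergodic theorem, we may fix $s^\infty\in\Omega$ such that $(s^\infty,m_k)$ is typical whenever $m_k\to\infty$. Let $s_n$ have law $\nu_n$ on $E_{\Lambda_n}$ and agree with $s^\infty$ elsewhere. Since $\partial D$ has zero area, Lemma~\ref{ergodic} has the following consequence.

\begin{corollary}\label{typical}
Every subsequence of $(s_n,n)$ has a further subsequence that is almost surely typical. \hfill\qed
\end{corollary}

\section{The walk in a typical network}\label{walk}

The arguments of this section are deterministic and follow familiar lines. We give them because our signs are not stationary. The first lemma is a Beurling estimate.

\begin{lemma}\label{beurling}
There are constants $C,\alpha>0$ such that the following holds for all $s\in\Omega$ and $1\le r\le R$. If a connected set of vertices $K$ meets both $B(v,r)$ and the complement of $B(v,R)$, then the walk from $v$ leaves $B(v,R)$ before hitting $K$ with probability at most $C(r/R)^\alpha$.
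\end{lemma}

\begin{proof}
By iteration over scales, it suffices to prove the following for large $r$. If $K$ meets $B(v,r)$ and leaves $B(v,3r)$, then from any point of $B(v,r)$ the walk hits $K'=K\cap B(v,3r)$ before leaving $B(v,8r)$ with probability bounded below.

Let $h$ be this probability, as a function of the starting point. The set $K'$ meets at least $r$ rows or at least $r$ columns. Along each of them $h$ falls from $1$ to $0$ within $12r$ steps, so the energy of $h$ is at least $1/24$. Let $\zeta$ be $1$ on $B(v,5r)$, zero outside $B(v,6r)$, and linear in the radius between. The function $h-\zeta$ vanishes on $K'$ and outside $B(v,8r)$, and $h$ is harmonic elsewhere. So the energy of $h$ equals $\sum_ec_e\nabla_eh\,\nabla_e\zeta$. By the Cauchy--Schwarz and Caccioppoli inequalities, this is at most $C$ times the maximum of $h$ on the annulus with radii $4r$ and $7r$. Result~\ref{harnack} now bounds $h$ from below on that annulus. Since $h$ is superharmonic in $B(v,8r)$, the bound extends to $B(v,r)$.
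\end{proof}

Lemma~\ref{beurling} implies that bounded harmonic functions are uniformly H\"older continuous in the interior. Indeed, if $u$ is harmonic on $B(v,R)$, then the maximum principle gives a path from $v$ to the outside on which $u\ge u(v)$, and another on which $u\le u(v)$. The walk from a point near $v$ is likely to hit each of them.

The next proof is the method of oscillating test functions from homogenization; see~\cite{jko}.

\begin{lemma}\label{harmonic}
Let $(s_k,m_k)$ be typical and let $U$ be open. Suppose that $u_k$ is harmonic for $s_k$ on $m_kU$ and that $|u_k|\le1$. Then the functions $z\mapsto u_k(m_kz)$ have a locally uniformly convergent subsequence, and every such limit is harmonic in the classical sense.
\end{lemma}

\begin{proof}
Convergent subsequences exist by H\"older continuity. Let $u$ be a limit.

We first construct test functions. Let $e_1,e_2$ be the unit vectors, and define operators on $L^2(\mu)$ by $D_ig=g\circ\theta_{e_i}-g$, with adjoints $D_i^*$. In $L^2(\mu;\R^2)$, let $\mathcal P$ be the closure of the fields $D\phi=(D_1\phi,D_2\phi)$, and let $\mathcal S$ be the closure of the fields $D^\perp\psi=(D_2^*\psi,-D_1^*\psi)$, where $\phi$ and $\psi$ are local. These spaces are orthogonal to each other and to the constants. A field $f$ orthogonal to both satisfies $D_1^*f_1+D_2^*f_2=0$ and $D_2f_1=D_1f_2$. Hence $(D_1^*D_1+D_2^*D_2)f_i=0$, and $f$ is constant by ergodicity. Thus $L^2(\mu;\R^2)=\mathcal P\oplus\mathcal S\oplus\R^2$.

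Let $c$ act on fields by multiplying the $i$th component by the conductance of the edge from $0$ to $e_i$. For $p\in\R^2$, let $\chi\in\mathcal P$ minimize $\langle p+\chi,c(p+\chi)\rangle$. Then $c(p+\chi)$ is orthogonal to $\mathcal P$, so it lies in $Ap+\mathcal S$, where $A$ is the symmetric matrix for which the minimum equals $p\cdot Ap$. The minimum is at least $\frac12|p|^2$ and is invariant under the quarter turn, so $A=\sigma I$ with $\sigma>0$. Consequently, for each $\varepsilon>0$ there are local functions $\phi_j,\psi_j$ and local fields $r_j$ such that
\begin{equation}\label{corrector}
c(e_j+D\phi_j)=\sigma e_j+D^\perp\psi_j+r_j,\qquad\mu(|r_j|^2)\le\varepsilon^2\qquad(j=1,2).
\end{equation}

Now write $m=m_k$, and regard a local function $g$ as the function $z\mapsto g(\theta_zs_k)$ on $\Z^2$. Then $D$ and $D^\perp$ become the lattice gradient $\nabla$ and its rotation $\nabla^\perp$. Let $\zeta$ be smooth with compact support in $U$, and put
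\[
\zeta_m(z)=\zeta(z/m),\qquad a_j(z)=m^{-1}(\partial_j\zeta)(z/m),\qquad\xi=\zeta_m+\sum_ja_j\phi_j .
\]
By~\eqref{corrector} and Taylor's theorem,
\[
c\nabla\xi=\sigma\nabla\zeta_m+\nabla^\perp\Big(\sum_ja_j\psi_j\Big)+\sum_ja_jr_j+O(m^{-2}),
\]
and all terms are supported on $O(m^2)$ edges. Take the inner product with $\nabla u_k$, whose $\ell^2$ norm on these edges is bounded by the Caccioppoli inequality. The left side gives $0$ because $u_k$ is harmonic, and the term with $\nabla^\perp$ gives $0$ by summation by parts. The last term gives $O(1/m)$. By typicality, $\limsup_k\|\sum_ja_jr_j\|_2\le C\varepsilon$, with $C$ depending only on $\zeta$. Finally, the first term on the right gives $-\sigma\int u\,\Delta\zeta+o(1)$. Letting $\varepsilon\to0$, we find that $\int u\,\Delta\zeta=0$, so $u$ is harmonic.
\end{proof}

\begin{corollary}\label{brownian}
Let $(s_k,m_k)$ be typical, and let $v_k/m_k$ converge to a point $z$ of an open disc. The walk from $v_k$, scaled by $1/m_k$ and stopped on leaving the disc, converges in law to stopped Brownian motion from $z$.
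\end{corollary}

\begin{proof}
Let $f$ be bounded and continuous. The expected value of $f$ at the exit point of a disc is a harmonic function of the starting point, and Lemma~\ref{beurling} shows that it is uniformly close to $f$ near the circle. By Lemma~\ref{harmonic}, exit distributions from discs therefore converge to harmonic measure. This also holds for discs whose centres vary with $k$ and converge.

Fix $\varepsilon>0$, and record the successive points at which the scaled walk has moved a distance $\varepsilon$ from the previous recorded point. Stop at the first such point within $2\varepsilon$ of the given circle. By the strong Markov property, this finite sequence converges in law to the corresponding sequence for Brownian motion. Up to that time, each path is within $O(\varepsilon)$ of the polygon through its recorded points. Afterwards, each path leaves the disc before moving a distance $\sqrt\varepsilon$, except with a probability that tends to $0$ with $\varepsilon$. For the walk this is Lemma~\ref{beurling}. Now let $\varepsilon\to0$.
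\end{proof}

\section{The scaling limit of a perturbed tree}\label{limit}

Result~\ref{YY} concerns one network and one domain, while ours change with $n$. We remove this difference by placing a subsequence of our networks in nested annuli of a single network.

\begin{lemma}\label{lerw}
Let $(s_n,n)$ be typical, and let $U$ be a bounded simply connected domain with locally connected boundary. Let $K_n\subset\Z^2$ be connected sets whose scaled complements $(\Z^2\setminus K_n)/n$ are uniformly bounded. Suppose that every compact subset of $U$ avoids $K_n/n$ for large $n$, and that $\sup_{p\in\partial U}\operatorname{dist}(p,K_n/n)\to0$. If $v_n/n\to z\in U$, then the scaled loop erasure of the walk from $v_n$ to $K_n$ converges in law to the $\SLE$ curve from $z$ in $U$.
\end{lemma}

\begin{proof}
After a translation we may assume that $v_n=0$ and $z=0$. It suffices to prove convergence along some subsequence of any given subsequence. Choose $M\ge1$ so that all the scaled complements lie in $(-M+1,M-1)^2$. The proof has three steps.

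\medskip\noindent\textbf{Step 1:} A single network.

Let $g_1,g_2,\dots$ be the indicators of the cylinder events, each with its $\mu$-mean subtracted. Typicality is automatically uniform over the rectangles in a fixed square. We can therefore choose $n_k\ge k^2Mn_{k-1}$ such that
\[
\Big|\sum_{z\in Q}g_j(\theta_zs_{n_k})\Big|\le n_k^2/k^3
\]
for all $j\le k$ and all rectangles $Q\subseteq[-Mn_k,Mn_k]^2$. Let $s^*$ agree with $s_{n_k}$ on the square annulus $A_k=n_k([-M,M]^2\setminus[-1/k,1/k]^2)$ for each $k\ge2$, and with $s^\infty$ elsewhere.

Consider the sum of $g_j(\theta_zs^*)$ over a rectangle in $[-m,m]^2$, and let $k$ be largest with $n_k/k\le m$. The square containing the earlier annuli contributes $O(m^2/k^2)$. The rest splits into a bounded number of rectangles. Those in $A_k$ contribute $O(n_k^2/k^3)=O(m^2/k)$, those carrying $s^\infty$ contribute $o(m^2)$, and their borders contribute $O(m)$. Hence $s^*$ is typical along every sequence of scales. By Corollary~\ref{brownian}, Result~\ref{YY} applies to $s^*$.

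\medskip\noindent\textbf{Step 2:} The lemma holds for $s^*$.

Let $\varphi$ map the unit disc conformally onto $U$, fixing $0$, and let $U_r=\varphi(B(0,r))$ for $r<1$. As $r\to1$, the $\SLE$ curve in $U_r$ converges to that in $U$, because $\varphi$ is uniformly continuous.

Fix $\varepsilon>0$, take $b$ much smaller than $\varepsilon$, and then take $r$ so close to $1$ that the distance from the points of $\partial U_r$ to $\partial U$ is much smaller than $b$. Let $n$ be large. For the scaled walk, let $t_1$ be the first time within $2b$ of $K_n/n$, let $t_2$ be the time of leaving $U_r$, and let $t_3$ be the time of hitting $K_n/n$. Then $t_1\le t_2\le t_3$. By Lemma~\ref{beurling}, with probability at least $1-\varepsilon$ the walk stays within $\varepsilon$ of its position at time $t_1$ during $[t_1,t_3]$, and within $2b$ of $K_n/n$ during $[t_2,t_3]$.

The loop erasures at times $t_2$ and $t_3$ agree up to the first vertex of the former that is visited during $[t_2,t_3]$. On the event above, this vertex was not visited before $t_1$. So the remaining parts of both curves consist of vertices visited during $[t_1,t_3]$, and the curves are within distance $2\varepsilon$. Result~\ref{YY} for $U_r$ now gives the claim.

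\medskip\noindent\textbf{Step 3:} From $s^*$ to $s_{n_k}$.

Fix a small $w\ne0$, and let $w_n$ be a vertex nearest to $nw$. In either network, generate the branch from $0$ to $K_n$ and then the branch from $w_n$, as in Result~\ref{wilson}. By Lemma~\ref{beurling}, the second scaled walk is likely to hit the first branch before leaving $B(0,\sqrt{|w|})$. By Corollary~\ref{brownian}, for fixed $\varepsilon$ the first walk is unlikely to return to that disc after leaving $B(0,\varepsilon)$. In both statements the exceptional probability tends to $0$ when first $n\to\infty$ and then $w\to0$. In this limit, the distance between the laws of the two branches therefore tends to $0$.

For fixed $w$ and $n=n_k$, Corollary~\ref{brownian} also shows that the scaled walk from $w_n$ reaches $K_n/n$ before approaching $[-1/k,1/k]^2$, with probability tending to $1$. Until then it sees the same conductances in $s^*$ and in $s_{n_k}$. So the laws of the branch from $w_n$ in the two networks differ by $o(1)$ in total variation. Letting $w\to0$, we conclude that the branches from $0$ have the same limit in both networks.
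\end{proof}

We pass from one branch to the whole tree by the argument of Schramm~\cite{schramm}, which was adapted to general planar graphs in~\cite{blr}.

\begin{lemma}\label{tree}
There is a random compact set of curves $\B_D$, whose law depends only on $D$, with the following property. If $(s_n,n)$ is typical and $F$ is the $s_n$-weighted tree of $G_{\Lambda_n}$, then $\B(F)$ converges in law to $\B_D$.
\end{lemma}

\begin{proof}
Fix distinct points $z_1,\dots,z_k\in D$. Define curves $\gamma_1,\dots,\gamma_k$ in turn, letting $\gamma_j$ be the $\SLE$ curve from $z_j$ in its component of $D\setminus(\gamma_1\cup\dots\cup\gamma_{j-1})$, continued along an earlier curve if it ends on one. These curves are simple, meet $\partial D$ only at their ends, and coincide after they first meet.

We claim that the branches of the vertices nearest to $nz_1,\dots,nz_k$ converge jointly to these curves. By induction and Skorokhod's theorem, we may suppose that the first $j-1$ branches converge almost surely. Let $K_n$ be their union with $\Z^2\setminus\Lambda_n$, in lattice units. Result~\ref{wilson} and Lemma~\ref{lerw} give the convergence of the next branch up to its first visit to $K_n$. Any limit of the rest of that branch is a terminal segment of an earlier curve, or a constant curve on $\partial D$. Such a segment is determined by its starting point, and the claim follows.

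Next we show that finitely many branches approximate all the others. Choose $a$ so that none of the grids $a+2^{-j}\Z^2$ meets $\partial D$. Let $N_j$ consist of the vertices nearest to the points of $n(a+2^{-j}\Z^2)$, and let $H_j$ be the union of $\Z^2\setminus\Lambda_n$ with the branches of the vertices in $N_j\cap\Lambda_n$. We consider $j$ up to the first value with $n2^{-j}\le\frac12$, for which $N_j=\Z^2$.

The set $H_j$ is connected, and every vertex is within $Cn2^{-j}$ of it. By Lemma~\ref{beurling}, a walk from any vertex hits $H_j$ before moving a distance $Cn2^{-j}$ with probability at least $\frac12$. So it moves a distance $Cj^2n2^{-j}$ before hitting $H_j$ with probability at most $2^{-j^2}$. By Result~\ref{wilson}, this bound applies to the branch of each of the $O(4^j)$ vertices in $N_{j+1}\cap\Lambda_n$. Thus, except with probability $O(\sum_{j\ge i}4^j2^{-j^2})$, every branch reaches $H_i$ within scaled distance $O(\sum_{j\ge i}j^22^{-j})$ of its start.

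Let $\B_i$ consist of the terminal segments of the branches from $N_i\cap\Lambda_n$, together with the constant curves on $\partial D$. We have shown that the distance between the laws of $\B(F)$ and $\B_i$ tends to $0$ when first $n\to\infty$ and then $i\to\infty$. By the claim, $\B_i$ converges in law for each fixed $i$, to a limit that does not depend on $(s_n)$. These limits form a Cauchy sequence, and we let $\B_D$ be its limit.
\end{proof}

\begin{theorem}\label{universal}
For every weak perturbation, $\B(F_n)$ converges in law to $\B_D$.
\end{theorem}

\begin{proof}
By the Conductance Lemma, $F_n$ is the $s_n$-weighted tree given $s_n$. By Corollary~\ref{typical} and Lemma~\ref{tree}, every subsequence has a further subsequence along which the conditional law of $\B(F_n)$ converges almost surely to that of $\B_D$. Taking expectations completes the proof.
\end{proof}

The zero perturbation is allowed, so $\B_D$ is the scaling limit of the wired uniform spanning tree found in~\cite{lsw}. It is built from $\SLE$ curves, and its law is conformally invariant. Theorem~\ref{universal} applies, for example, to spanning trees weighted by their number of leaves, and more generally by their degrees.

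\begin{corollary}
Let $f\colon\{1,2,3,4\}\to\R$ satisfy $|f-1|\le1/x_0$. If a spanning tree $F$ of $G_{\Lambda_n}$ is chosen with probability proportional to $\prod_{v\in\Lambda_n}f(\deg_Fv)$, then $\B(F)$ converges in law to $\B_D$.
\end{corollary}

\begin{proof}
Set $f(0)=1$, write $f=1+(f-1)$, expand the product, and split each set of vertices into its components $A$. This gives the sum in Lemma~\ref{completion} with $w_A=\prod_{v\in A}(f(\deg_Fv)-1)$. Since $|w_A|\le x_0^{-|A|}$, the proof of Corollary~\ref{isweak} shows that the perturbation is weak.
\end{proof}

\section{The scaling limit of a random subtree}\label{subtrees}

It remains to show that a random subtree is close to its completion. Let $W$ be the set of vertices missed by the subtree. A \emph{cluster} is a component of $W$ when diagonal neighbours are also regarded as adjacent, so every cluster is a union of holes.

\begin{lemma}\label{holes}
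Let $x\ge x_0$. For the random subtree of $G_{\Lambda_n}$ or $\Gamma_n$, with probability tending to $1$, every cluster has at most $3\log_2n$ vertices.
\end{lemma}

\begin{proof}
Write $G$ for the graph in question. The probability of a given set $W$ is proportional to $x^{-|W|}\tau(G-W)$. If $A$ is a cluster of $W$, then every spanning tree of $G-W$ extends to a spanning tree of $G-(W\setminus A)$. So a given set $A$ is a cluster with probability at most $x^{-|A|}$. There are $O(n^2\,64^k)$ possible clusters of size $k$, and $x\ge128$. A union bound finishes the proof.
\end{proof}

\begin{theorem}\label{wired}
Let $x\ge x_0$, and let $T_n$ be the random subtree of the wired grid $G_{\Lambda_n}$ with weight $x$. Then $\B(T_n)$ converges in law to the scaling limit $\B_D$ of the uniform spanning tree.
\end{theorem}

\begin{proof}
Let $F_n$ be the completion of $T_n$. Every branch of $T_n$ is a branch of $F_n$. Every other branch of $F_n$ runs inside one hole, and then either ends or continues as a branch of $T_n$. By Lemma~\ref{holes}, the distance between $\B(T_n)$ and $\B(F_n)$ tends to $0$ in probability. Now apply Corollary~\ref{isweak} and Theorem~\ref{universal}.
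\end{proof}

For the ordinary grid, we view a subtree $T$ as the walls of a maze. An \emph{escape path} is a self-avoiding path in $\Z^2$ that starts in $\Lambda_n$, stops at its first vertex outside $\Lambda_n$, and crosses no edge of $T$. Let $\B^*(T)$ be the set of all escape paths, scaled by $1/n$, together with the constant curves on the boundary of the unit square.

\begin{theorem}\label{free}
Let $x\ge x_0$, and let $T_n$ be the random subtree of the $n\times n$ grid with weight $x$. Then $\B^*(T_n)$ converges in law to $\B_{(0,1)^2}$.
\end{theorem}

\begin{proof}
Let $F_n$ be the completion of $T_n$. Every branch of the dual tree $F_n^*$ is an escape path. By Corollary~\ref{isweak} and Theorem~\ref{universal}, it suffices to show that all escape paths from the same vertex are close to each other.

Let $H$ be the plane graph induced by $V(T_n)$. The duals of the edges of $H$ not in $T_n$ form a tree on the faces of $H$. An escape path crosses each edge at most once, so its crossings of edges of $H$ trace the unique path in this tree from its starting face to the outer face. Two escape paths from the same vertex therefore cross the same edges of $H$ in the same order. All their other steps cross edges with an end in $W$. The missing corners of a unit square belong to one cluster, so each run of such steps stays next to a single cluster. By Lemma~\ref{holes}, with probability tending to $1$, any two such paths are within scaled distance $O(n^{-1}\log n)$.
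\end{proof}

\section{Concluding remarks}

We have shown that a random subtree of the grid with large weight is conformally invariant in the limit, although it need not be spanning and its law is not that of a loop-erased walk construction in any fixed network that we know. Randomizing the network supplies such a construction, and the same device handles every weak symmetric perturbation of the uniform spanning tree.

The main question left open is the range of weights. We made no attempt to optimize $x_0$, and our method does not reach the uniformly random subtree of the simple grid. We conjecture that Theorems~\ref{wired} and~\ref{free} hold for every $x>1/\lambda$, where $\lambda$ is the exponential growth rate of the number of subtrees of $\Z^2$ containing the origin. This range includes $x=1$. Schramm's problem lies at its endpoint, where a different limit is expected. It would also be of interest to prove that the contour of the subtree converges to $\mathrm{SLE}_8$.

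\begin{thebibliography}{99}
\small

\bibitem{abnw} M.~Aizenman, A.~Burchard, C.~M. Newman and D.~B. Wilson, \emph{Scaling limits for minimal and random spanning trees in two dimensions}, Random Structures Algorithms \textbf{15} (1999), 319--367.

\bibitem{bchs} R.~Bauerschmidt, N.~Crawford, T.~Helmuth and A.~Swan, \emph{Random spanning forests and hyperbolic symmetry}, Comm. Math. Phys. \textbf{381} (2021), 1223--1261.

\bibitem{blr} N.~Berestycki, B.~Laslier and G.~Ray, \emph{Dimers and imaginary geometry}, Ann. Probab. \textbf{48} (2020), 1--52.

\bibitem{bs} M.~Biskup and H.~Spohn, \emph{Scaling limit for a class of gradient fields with nonconvex potentials}, Ann. Probab. \textbf{39} (2011), 224--251.

\bibitem{bd} R.~Bubley and M.~Dyer, \emph{Path coupling: a technique for proving rapid mixing in Markov chains}, Proc. 38th FOCS (1997), 223--231.

\bibitem{cjw} S.~Cambie, J.~Jooken and S.~Wagner, \emph{On the extrema of the mean subtree order of graphs}, arXiv:2508.20593.

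\bibitem{cww} S.~Cambie, S.~Wagner and H.~Wang, \emph{On the maximum mean subtree order of trees}, European J. Combin. \textbf{97} (2021), 103388.

\bibitem{cjlm} J.~Chen, X.~Jin, Z.~Li and H.~Ma, \emph{Subtree counts and the maximum mean subtree order}, arXiv:2609.14355.

\bibitem{chin} A.~J. Chin, G.~Gordon, K.~J. MacPhee and C.~Vincent, \emph{Subtrees of graphs}, J. Graph Theory \textbf{89} (2018), 413--438.

\bibitem{delmotte} T.~Delmotte, \emph{Parabolic Harnack inequality and estimates of Markov chains on graphs}, Rev. Mat. Iberoamericana \textbf{15} (1999), 181--232.

\bibitem{dky} H.~Duminil-Copin, G.~Kozma and A.~Yadin, \emph{Supercritical self-avoiding walks are space-filling}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{50} (2014), 315--326.

\bibitem{ds} B.~Duplantier and H.~Saleur, \emph{Exact critical properties of two-dimensional dense self-avoiding walks}, Nuclear Phys. B \textbf{290} (1987), 291--326.

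\bibitem{fm} L.~Fredes and J.-F. Marckert, \emph{Models of random subtrees of a graph}, arXiv:2102.12738.

\bibitem{gmt} A.~Giuliani, V.~Mastropietro and F.~L. Toninelli, \emph{Height fluctuations in interacting dimers}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{53} (2017), 98--168.

\bibitem{j1} R.~E. Jamison, \emph{On the average number of nodes in a subtree of a tree}, J. Combin. Theory Ser. B \textbf{35} (1983), 207--223.

\bibitem{jiang} E.~H. Jiang et al., \emph{Continual graph memory and community infrastructure for AI-assisted mathematical discovery}, arXiv:2610.02945, Supplementary Note 9.

\bibitem{jko} V.~V. Jikov, S.~M. Kozlov and O.~A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.

\bibitem{kp} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. \textbf{103} (1986), 491--498.

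\bibitem{lsw} G.~F. Lawler, O.~Schramm and W.~Werner, \emph{Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. \textbf{32} (2004), 939--995.

\bibitem{lp} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{mo} L.~Mol and O.~R. Oellermann, \emph{Maximizing the mean subtree order}, J. Graph Theory \textbf{91} (2019), 326--352.

\bibitem{rw} D.~Ralaivaosaona and S.~Wagner, \emph{On the distribution of subtree orders of a tree}, Ars Math. Contemp. \textbf{14} (2018), 129--156.

\bibitem{rs} S.~Rohde and O.~Schramm, \emph{Basic properties of SLE}, Ann. of Math. \textbf{161} (2005), 883--924.

\bibitem{schramm} O.~Schramm, \emph{Scaling limits of loop-erased random walks and uniform spanning trees}, Israel J. Math. \textbf{118} (2000), 221--288.

\bibitem{icm} O.~Schramm, \emph{Conformally invariant scaling limits: an overview and a collection of problems}, Proc. ICM Madrid 2006, Vol.~I, 513--543.

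\bibitem{ww} S.~Wagner and R.~Wang, \emph{The distribution of subtrees in dense graphs and the roots of the subtree polynomial}, arXiv:2605.03583.

\bibitem{yy} A.~Yadin and A.~Yehudayoff, \emph{Loop-erased random walk and Poisson kernel on planar graphs}, Ann. Probab. \textbf{39} (2011), 1243--1285.

\end{thebibliography}

\end{document}
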